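\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assertion}[theorem]{Assertion}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

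\begin{document}
\title{Sharp curvature conditions for the properness of embedded minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use the analysis of nonproper leaves through their stable limit leaves, as carried out by Meeks, P\'erez and Ros~\cite{mpr}, to find the curvature decay that forces a complete embedded minimal hypersurface of $\R^{n+1}$ to be proper. For $3\le n\le 5$, it is proper if its second fundamental form is $O(|X|^{-(n-2)/(n-1)})$. For every $n\ge3$ and every slower decay rate, we construct a nonproper example. In particular, bounded curvature does not imply properness in $\R^4$ or in any higher dimension.
\end{abstract}

\section{Introduction.}
The embedded Calabi-Yau problem asks when a complete embedded minimal hypersurface of Euclidean space must be proper. In $\R^3$ this holds under bounded curvature (Rosenberg~\cite{ro}), finite topology (Colding and Minicozzi~\cite{cm2}) or positive injectivity radius (Meeks and Rosenberg~\cite{mr2}). The structure theorems of Meeks, P\'erez and Ros~\cite{mpr} extend the first of these results to leaves of minimal laminations with countably many singularities. Their argument is that a nonproper leaf accumulates on limit leaves, which are stable and hence planes. If its curvature were bounded near such a plane, the leaf would be graphical there, and a catenoid barrier rules this out; see item~5.2(a) of Theorem~4.1 in~\cite{mpr}.

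Much less is known in $\R^{n+1}$ for $n\ge 3$, where the catenoid lies in a slab. Aryan and McWeeney~\cite{am} constructed complete embedded minimal hypersurfaces that are not proper; these have unbounded curvature. Aryan, McWeeney and Tinaglia~\cite{amt} then proved properness in $\R^4$ for bounded curvature and finite second Betti number. These works leave open whether bounded curvature alone implies properness, as it does in $\R^3$. In this paper we show that it does not, and for $n\le5$ we determine the condition that replaces it.

We write points of $\R^{n+1}=\R^n\times\R$ as $X=(x,t)$, with $n\geq 3$. Open balls of $\R^n$ are written $B(p,R)$, and $\B(R)=\{X\in\R^{n+1}:|X|<R\}$. Embedded means injectively immersed, and $A$ is the second fundamental form. We set
\[
\gamma=\frac{n-2}{n-1}.
\]

\begin{definition}
A {\it decay rate} is a nonincreasing function $\omega\colon[0,\infty)\to(0,\infty)$ such that $R\,\omega(R)$ is nondecreasing. It is {\it slow} if $R^\gamma\omega(R)$ is unbounded. For instance, $(1+R)^{-\alpha}$ is a slow decay rate when $0\le\alpha<\gamma$.
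\end{definition}

\begin{theorem}\label{proper}
Let $3\le n\le5$ and let $M\subset\R^{n+1}$ be a complete, connected, embedded minimal hypersurface. If $(1+|X|)^\gamma|A|$ is bounded on $M$, then $M$ is proper.
\end{theorem}

\begin{theorem}\label{main}
Let $n\ge3$ and let $\omega$ be a slow decay rate. There exist complete, connected, embedded minimal hypersurfaces $M\subset\R^{n+1}$ satisfying
\begin{equation}\label{curv}
|A|\le\omega(|X|)\ \text{ on }M,\qquad \int_M|A|^p<\infty\ \text{ for all }p>n,
\end{equation}
of each of the following two types.
\begin{enumerate}[1.]
\item $M$ is not proper. It is properly embedded in the open halfspace $\{t>0\}$, and its closure is $M\cup\{t=0\}$.
\item $M$ is proper, and $\mathrm{Vol}(M\cap\B(R))\ge\Theta(R)$ for all large $R$, where $\Theta$ is any nondecreasing function given in advance.
\end{enumerate}
\end{theorem}

These theorems have the following consequences.
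\begin{enumerate}[(I)]
\item With $\omega=1$, item~1 shows that Rosenberg's theorem fails for all $n\ge3$, and that the topological hypothesis in~\cite{amt} cannot be dropped.
\item For $3\le n\le 5$ and any decay rate $\omega$, the bound $|A|\le\omega(|X|)$ forces properness if and only if $R^\gamma\omega(R)$ is bounded. In $\R^4$ the threshold is $|X|^{-1/2}$. For $n=2$ one has $\gamma=0$, which is Rosenberg's hypothesis.
\item For $n\geq 3$, the earlier properness criteria known to us that involve only the curvature are scale invariant. They are $\int|A|^n<\infty$ (Anderson~\cite{an}) and $\limsup d\,|A|<1$, where $d$ is the intrinsic distance to a point (Bessa, Jorge and Montenegro~\cite{bjm}). By~(\ref{curv}), the exponent in the first one cannot be increased.
\item A connected, properly embedded minimal surface of bounded curvature in $\R^3$ has at most cubic area growth (Meeks and Rosenberg~\cite{mr3}). By item~2, no growth bound holds for $n\ge3$.
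\end{enumerate}

Theorem~\ref{proper} follows the scheme of~\cite{mpr} described above, with a catenoid barrier whose size depends on its position. That proof also indicates the shape of a counterexample. It should consist of almost horizontal sheets that accumulate on a hyperplane, and a neck of size $c$ on a low sheet must lie at a distance $D$ with $c^{n-1}\ll D^{n-2}$. The difficulty is that the low sheets are too close to each other to be joined by large necks. We pull them apart locally by a cascade. Very large necks between two high sheets lift the lower of the two. This makes room for smaller necks one level below, which lift the next sheet, and so on. A flux argument then balances infinitely many cascades at once.

Gluing of higher dimensional catenoids goes back to Fakhi and Pacard~\cite{fp}, and was developed in~\cite{co,am}. The forces between necks are analogous to those of Traizet~\cite{tr}, and the top of each cascade is modeled on his Costa-Hoffman-Meeks configurations. The removal of obstructions by balancing and a fixed point theorem comes from Kapouleas~\cite{ka}. The splitting of one equation into a coupled system is in the spirit of del Pino, Kowalczyk and Wei~\cite{dkw}. Chains of shrinking necks, each at a critical point of the Green function of the previous one, appear in closed three-manifolds in the work of Qiu and Yin~\cite{qy}.

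We do not prove Theorem~\ref{proper} for $n\ge6$; the restriction comes only from Theorem~\ref{bern} below. Also, our examples use sheets of unbounded height, and we expect this to be necessary.

\begin{conjecture}
A complete, connected, embedded minimal hypersurface with bounded curvature that lies in a slab of $\R^4$ is proper.
\end{conjecture}

Section~\ref{s2} collects facts about limit leaves and the catenoid, and Section~\ref{s3} contains the proof of Theorem~\ref{proper}. We describe the cascades in Section~\ref{s4} and solve the minimal hypersurface equation in Section~\ref{s5}. Section~\ref{s6} completes the proof of Theorem~\ref{main}.

\section{Preliminaries.}\label{s2}
Let $\cM(u)=\mathrm{div}\big(\nabla u/\sqrt{1+|\nabla u|^2}\big)$ be the mean curvature operator for graphs. The following example serves both as a barrier and as a building block.

\begin{example}
For $r\ge1$ put
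\[
\Gamma(r)=\frac{r^{2-n}}{n-2},\qquad \kappa(r)=\int_r^\infty\frac{ds}{\sqrt{s^{2n-2}-1}},\qquad T=\kappa(1).
\]
We use the same formula for $\Gamma$ when $0<r<1$. One has $\kappa\ge\Gamma$, and both $\kappa/\Gamma$ and $\kappa'/\Gamma'$ are $1+O(r^{2-2n})$ for $r\ge2$. The {\it catenoid} $\cC$ is the union of the minimal graphs $\cC^\pm=\{(y,\pm(T-\kappa(r))):r=|y|\ge1\}$. It has $|A|^2=n(n-1)r^{-2n}$. Let $\nu$ be the unit normal that points up on $\cC^+$. Its horizontal part is $\nu'=-y/r^n$.
\end{example}

We will use the next two results.

\begin{theorem}[Stable Limit Leaf Theorem~\cite{mpr2}]\label{sll}
Every two-sided cover of a limit leaf of a codimension one minimal lamination of a Riemannian manifold is stable.
\end{theorem}

\begin{theorem}[\cite{cl,clms,ma}]\label{bern}
For $3\le n\le5$, a complete, connected, two-sided, stable minimal immersed hypersurface of $\R^{n+1}$ is a hyperplane.
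\end{theorem}

The following consequence is known; compare Lemma~2.11 in~\cite{am}.

\begin{corollary}\label{planes}
Let $3\le n\le 5$ and let $M\subset\R^{n+1}$ be a complete, connected, embedded minimal hypersurface with bounded curvature. If a divergent sequence in $M$ converges in $\R^{n+1}$, then its limit lies in a hyperplane contained in $\overline M-M$. The hyperplanes obtained in this way are parallel.
\end{corollary}
\begin{proof}
By the curvature bound, $\overline M$ is a minimal lamination with complete leaves, one of which is $M$. See Appendix~B of~\cite{cm1}, whose proof does not depend on the dimension. The leaf through the limit point is a limit leaf, so it is a hyperplane by Theorems~\ref{sll} and~\ref{bern}. It differs from $M$ because $M$ is not proper. Distinct leaves are disjoint, which gives the remaining claims.
\end{proof}

We now turn to perturbations of $\cC$. Fix a smooth $O(n)$-equivariant vector field $\xi$ along $\cC$, with $\langle\xi,\nu\rangle>0$ and $\xi=\pm\ee_{n+1}$ on $\cC^\pm\cap\{r\ge2\}$. For a small function $\psi$ on $\cC$, let $\cC_\psi$ be the hypersurface parameterized by $Y\mapsto Y+\psi(Y)\xi(Y)$. Let $\cH(\psi)$ be its mean curvature with respect to the normal close to $\nu$. Over $\{r\ge2\}$, $\cC_\psi$ consists of the graphs of $\pm(T-\kappa+\psi^\pm)$, where $\psi^\pm=\psi|_{\cC^\pm}$, and there $\cH(\psi)=\cM(\psi^\pm-\kappa)$. The linearization of $\cH$ at $0$ is
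\[
\cL\psi=J(\langle\xi,\nu\rangle\psi),\qquad J=\Delta_\cC+|A|^2.
\]

Let $\|f\|_{m,\beta}$ be the supremum over $Y\in\cC$ of $r(Y)^\beta$ times the $C^{m,1/2}$ norm of $f$ on the intrinsic ball of radius $r(Y)/10$ about $Y$, with lengths measured in units of $r(Y)$. Fix a smooth nondecreasing function $\chi(r)$ with $\chi=0$ for $r\le2$ and $\chi=1$ for $r\ge3$. Let $\chi^\pm$ equal $\chi$ on $\cC^\pm$ and $0$ on $\cC^\mp$. We use two Banach spaces:
\begin{itemize}
\item $\cX$ consists of the functions $\psi=\psi^+_\infty\chi^++\psi^-_\infty\chi^-+\psi_0$, where $\psi^\pm_\infty\in\R$, with norm $|\psi^+_\infty|+|\psi^-_\infty|+\|\psi_0\|_{2,n-2}$.
\item $\cY$ consists of the functions with finite norm $\|f\|_{0,n+1/2}$.
\end{itemize}
The nonlinear part of $\cM$ is at least cubic in the derivatives, and $3n-2>n+\frac12$. Hence, for small $\psi$,
\begin{equation}\label{quad}
\|\cH(\psi)-\cL\psi\|_\cY\le C\|\psi\|_\cX^2 .
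\end{equation}

\begin{proposition}\label{linear}
Let $Z=(1-\chi)\nu'$. There is a bounded, $O(n)$-equivariant linear operator $\cR\colon\cY\to\cX$ such that for every $f\in\cY$,
\[
\cL\cR f=f+\lambda\cdot Z\quad\text{for some }\lambda\in\R^n.
\]
On bounded subsets of $\cY$, $\cR$ is continuous for locally uniform convergence.
\end{proposition}
\begin{proof}
Multiplication by $\langle\xi,\nu\rangle=1+O(r^{2-2n})$ is an isomorphism of $\cX$, so we may replace $\cL$ by $J$.

We first recall why the space $\mathcal J$ of Jacobi functions in $\cX$ has dimension at most $n+2$; compare~\cite{fp}. Expand in spherical harmonics. In degree $l$ one obtains a second order ordinary differential equation with exponents $l$ and $2-n-l$ at each end. Degree $0$ contributes at most two dimensions. Degree $1$ contributes at most $n$, and the components of $\nu'$ show that $r^{1-n}$ solves the equation in this degree. Let $v$ be a bounded solution in degree $l\ge2$. Then $w=r^{n-1}v$ tends to zero at both ends. In terms of the signed distance $s$ to the waist, it satisfies $(r^{1-n}w')'=c\,r^{-1-n}w$ with $c>0$. So $w=0$ by the maximum principle.

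Next, the function
\[
b(s)=\int_{|s|}^\infty r(s')^{1-n}\int_0^{s'}r(s'')^{-3/2}\,ds''\,ds'
\]
satisfies $\Delta_\cC b=-r^{-n-1/2}$ and $0<b\le Cr^{2-n}$. Using $b$ as a barrier on an exhaustion, and Schauder estimates, we obtain a right inverse $\mathcal G$ of $\Delta_\cC$ with $\|\mathcal Gf\|_{2,n-2}\le C\|f\|_\cY$. The harmonic functions $1,t$ lie in $\cX$, and $f\mapsto|A|^2\mathcal Gf$ is compact on $\cY$. Hence
\[
\cY\oplus\mathrm{span}\{1,t\}\to\cY,\qquad (f,\eta)\mapsto J(\mathcal Gf+\eta)=f+|A|^2(\mathcal Gf+\eta)
\]
is Fredholm of index $2$. Its kernel injects into $\mathcal J$, so its range has codimension at most $n$. By Green's formula, $\int_\cC(J\phi)\,\nu'=0$ for $\phi\in\cX$, whereas $\int_\cC Z\otimes\nu'$ is a positive multiple of the identity. So the components of $Z$ span a complement of the range.

It follows that $J\phi=f+\lambda\cdot Z$ has a unique solution $(\phi,\lambda)\in\cX\times\R^n$ with $\int(1-\chi)\phi\, v=0$ for all $v\in\mathcal J$, and that its norm is at most $C\|f\|_\cY$. Uniqueness gives equivariance. Together with the Arzel\`a-Ascoli theorem, it also gives the continuity statement.
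\end{proof}

\section{The proof of Theorem~\ref{proper}.}\label{s3}
Suppose that $|A|\le K(1+|X|)^{-\gamma}$ and that $M$ is not proper. By Corollary~\ref{planes}, after a rigid motion and a change of $K$, we have
\[
M\subset\{t>0\},\qquad \{t=0\}\subset\overline M .
\]
Put $\ell(x)=(1+|x|)^\gamma$. On the intrinsic ball of radius $\ell(x)/2$ about a point $(x,t)\in M$ we have $|A|\le2K/\ell(x)$, and so $\mathrm{Ric}\ge-4K^2/\ell(x)^2$. The Cheng-Yau estimate~\cite{cy} for the positive harmonic function $t$ gives
\begin{equation}\label{cy}
|\nabla^M t|\le C_0\,t/\ell(x)
\end{equation}
for some $C_0=C_0(n,K)\ge1$. Let $\tau=1/(2C_0)$ and $\cW=\{0<t<\tau\ell(x)\}$. Near each point of $M\cap\overline\cW$, the hypersurface is a graph of slope less than~$1$. Therefore:
\begin{enumerate}[(P1)]
\item A piecewise smooth path in $\R^n$ lifts uniquely to $M$ from any point of $M\cap\cW$ above its initial point. By completeness, the lift continues until it reaches $\{t=\tau\ell(x)\}$.
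\item Since $M$ is embedded, two different lifts of a path keep their vertical order. So the lower one stays in $\cW$ as long as the upper one does.
\item If $(x,t)\in M$ and $te^{2C_0R}<\tau$, then by~(\ref{cy}) the lifts of radial segments form a graph over $B(x,R)$ of height at most $te^{2C_0R}$.
\end{enumerate}

The next statement is a version of Lemma~1.4 in~\cite{mr1}.

\begin{assertion}
Every intrinsic component $V$ of $M\cap\cW$ is a graph over an open subset of $\R^n$.
\end{assertion}
\begin{proof}
Otherwise a path in $V$ joins two points $(x,t_0)$ and $(x,t_1)$ with $t_1<t_0$. It projects to a loop. By (P2), this loop can be lifted repeatedly, producing points $(x,t_i)\in V$ with $t_i$ strictly decreasing to some $t_\infty\ge0$. These points diverge in $M$, since the projection is locally injective on $M\cap\cW$. By Corollary~\ref{planes}, $M$ is disjoint from $\{t=t_\infty\}$. As $M$ is connected, has points above this hyperplane and has $\inf_Mt=0$, we get $t_\infty=0$. By (P3), the lift of the loop from $(x,t_i)$ is then closed for $i$ large. This contradicts $t_{i+1}<t_i$.
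\end{proof}

\begin{assertion}\label{low}
There is $t_*>0$ such that every point $(0,t_0)\in M\cap\cW$ has $t_0\ge t_*$.
\end{assertion}
\begin{proof}
Write the component of $M\cap\cW$ through $(0,t_0)$ as the graph of $u\colon\Omega\to(0,\infty)$. If $\Omega=\R^n$, then $u$ is constant by Moser's Harnack inequality~\cite{mo}, and $M$ is a hyperplane, which is proper. So there is a point $y\notin\Omega$, and we take $|y|$ minimal.

Extend $u$ by $\tau\ell$ outside $\Omega$. By (P1), $u$ tends to $\tau\ell$ at the point where a segment first leaves $\Omega$, so the extension is $1$-Lipschitz. Let $c=\tau\ell(y)/(1+T)$. Then $u\ge cT$ on $\overline B(y,c)$. By the choice of $y$, we also have $u\ge cT$ outside $\Omega$.

The half catenoid $v(x)=c\,\kappa(|x-y|/c)$ satisfies $v\le cT$ and tends to $0$ at infinity. The maximum principle on $\Omega-\overline B(y,c)$ gives $u\ge v$ there. If $|y|\le c$, then $t_0\ge cT\geq \tau T/(1+T)$. Otherwise, since $\ell(y)^{n-1}=(1+|y|)^{n-2}$,
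\begin{equation}\label{barrier}
t_0\ge v(0)\ge\frac{c^{n-1}}{(n-2)|y|^{n-2}}\ge\frac1{n-2}\Big(\frac{\tau}{1+T}\Big)^{n-1}.
\end{equation}
Both lower bounds are independent of the component.
\end{proof}

The origin lies in $\overline M$, so (P3) gives points $(0,t_0)\in M$ with $t_0$ arbitrarily small. This contradicts Assertion~\ref{low} and proves Theorem~\ref{proper}.

\section{The configurations of necks.}\label{s4}
Fix $n\ge3$, a slow decay rate $\omega$, and a sequence $0=h_0\ge h_{-1}\ge h_{-2}\ge\cdots$. From now on, $C$ and the constants implicit in $O(\cdot)$ depend only on $n$. The number $\de>0$ will be taken small, depending only on $n$.

Our hypersurface will have one sheet for each $k\in\Z$. A {\it neck} $e$ is specified by a {\it level} $k\in\Z$, a {\it center} $p_e\in\R^n$ and a {\it size} $c_e>0$. It will join sheets $k$ and $k+1$. We write
\[
q_e=c_e^{n-1},\qquad r_e(x)=|x-p_e|,\qquad d_{ee'}=|p_e-p_{e'}|.
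\]
Let $E_k$ be the set of necks of level $k$. Then $N_k=E_k\cup E_{k-1}$ is the set of necks on sheet $k$. We write $e\sim e'$ if $e\ne e'$ and their levels differ by at most one.

Let $G\subset O(n)$ be the finite group generated by the coordinate reflections and the interchange of $x_2$ and $x_3$. Put $\vv_i=\ee_2$ for $i$ even and $\vv_i=(\ee_2+\ee_3)/\sqrt2$ for $i$ odd. The orbit $G\vv_{i-1}$ is the set of vertices of a square. The potential $\sum_{p\in G\vv_{i-1}}\Gamma(|x-p|)$ at $x=a\ee_1+b\vv_i$ equals
\[
V(a,b)=\frac2{n-2}\sum_\pm\big(1+a^2+b^2\pm\sqrt2\,b\big)^{1-n/2}.
\]
Note that $\partial_aV$ has the sign of $-a$, and that $\partial_bV<0$ for $b=3/4$. Also $V(0,b)=V(0,0)+(n-2)b^2+O(b^4)$. So we can fix $a_*,b_*\in(0,\frac12)$ with $\partial_bV(a,b_*)>0$ for $|a|\le a_*$. Put
\[
\mu_*=2^{2-n}+2^{2-n/2},\qquad \mu_-=\mu_*/2,\qquad\mu_+=2^n\mu_* .
\]
Fix positive constants $\sigma_\pm,\mu'_\pm$ such that
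\begin{equation}\label{boxes}
\sigma_-<\frac{V(a,b)}{2T}<\sigma_+,\qquad \mu'_-<2^{2-n}\,\frac{\mu^2-4\mu+16}{\mu}<\mu'_+
\end{equation}
whenever $|a|\le a_*$, $b_*\le b\le\frac34$ and $\mu_-\le\mu\le\mu_+$.

The necks come in {\it stages} $j=1,2,\ldots$. Stage $j$ has two lengths $D_j$ and $L_j$. As suggested by~(\ref{barrier}), they are related by
\begin{equation}\label{LD}
L_j^{n-1}=2^{-j}D_j^{n-2}.
\end{equation}
It also has the following {\it parameters}, from which we omit the index $j$:
\begin{gather*}
\mu\in[\mu_-,\mu_+],\qquad\mu'\in[\mu'_-,\mu'_+],\qquad a_0\in[-1,1],\\
(a_i,b_i,\sigma_i)\in[-a_*,a_*]\times[b_*,\tfrac34]\times[\sigma_-,\sigma_+]\qquad(1\le i\le4j-3).
\end{gather*}
Put $s_0=D_j+a_0L_j$, $\rho_0=L_j$ and $c_0=\de L_j$. With $q_i=c_i^{n-1}$, define recursively
\[
s_i=s_{i-1}+a_i\rho_{i-1},\qquad\rho_i=b_i\rho_{i-1},\qquad c_i=\sigma_i\,q_{i-1}\rho_{i-1}^{2-n}.
\]

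\begin{definition}
Stage $j$ consists of the following $G$-orbits of necks.
\begin{itemize}
\item The {\it central neck} has level $3j-1$, center $0$, and $q_e=\mu'q_0$.
\item The two {\it apexes} have level $3j-2$, centers $\pm D_j\ee_1$, and $q_e=\mu q_0$.
\item For $0\le i\le4j-3$, {\it ring} $i$ consists of eight necks of level $3j-3-i$ and size $c_i$, centered at the orbit of $s_i\ee_1+\rho_i\vv_i$.
\end{itemize}
The noncentral necks form two {\it clusters}, which lie within distance $6L_j$ of $D_j\ee_1$ and of $-D_j\ee_1$. The central neck, the apexes and the necks of ring~$0$ are called {\it principal}.
\end{definition}

Thus stage $j$ occupies levels $-j,\ldots,3j-1$, and each level $k\ge0$ contains exactly one principal orbit. For $\de$ small, induction on $i$ gives
\begin{equation}\label{ratio}
c_i\le\de\rho_i\quad(i\geq 0),\qquad c_i\le C\de\,c_{i-1}\quad(i\ge1).
\end{equation}
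So the sizes in stage $j$ lie in an interval $[\underline c_j,L_j]$, where $\underline c_j/L_j>0$ depends only on $n,\de,j$. By~(\ref{LD}), $\underline c_j$ is a fixed multiple of $D_j^\gamma$. Since $\omega$ is slow, we can put $D_0=1$ and choose the $D_j$ successively so that
\begin{equation}\label{choice}
\begin{gathered}
L_j\le\de D_j,\qquad D_{j-1}^{n-1}\le\de^2D_j,\\
2^j+D_{j-1}+|h_{-j}|\le\de\,\underline c_j,\qquad 2^j\le\de\,\underline c_j\,\omega(D_j).
\end{gathered}
\end{equation}

\begin{lemma}
The following properties hold for all values of the parameters.
\begin{enumerate}[{\rm ({A}1)}]
\item Let $e\sim e'$. If they are in one cluster and $e$ is in ring $i$, then $\rho_i/C\le d_{ee'}\le C\rho_i$. If they are not in one cluster, then $d_{ee'}\ge D_j/2$, where $j$ is the larger of their stages. In all cases $c_e+c_{e'}\le C\de\,d_{ee'}$.
\item A neck of stage $j$ satisfies $q_er_e^{2-n}\le C2^{-j}$ and $c_e\le4\de r_e$ wherever $r_e\ge D_j/4$.
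\item Let $k\le3j$ and $D_j/2\le|x|\le2D_j$. Every $e\in N_k$ of a stage $j'\ne j$ has $r_e(x)\ge\frac14\max(D_j,D_{j'})$. The sum of $q_er_e(x)^{1-n}$ over all these necks is at most $C\de(\underline c_j/D_j)^{n-1}$.
\item For every neck $e$, $\ \sum_{e'\sim e}q_{e'}\,d_{ee'}^{1-n}\,(d_{ee'}/c_e)^{1/2}\le C\de$.
\item List the orbits in $N_k$ as $O_1,O_2,\ldots$ by increasing stage, and within a stage by increasing level. If $e\in O_m$, then the sum of $q_{e'}$ over $O_1\cup\dots\cup O_m$ is at most $Cq_e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each stage has at most $16$ necks on a sheet. The central neck of a stage $j'>j$ lies on no sheet $k\le3j$. Consecutive rings are rotated by $\pi/4$ about the $x_1$-axis. With these remarks, (A1), (A2) and the first claim of (A3) follow from~(\ref{LD})--(\ref{choice}).

On a given sheet, the sum of $q_e$ over the stages before $j$ is at most $CD_{j-1}^{n-1}\le C\de\,\underline c_j^{\,n-1}$. Together with~(\ref{ratio}), this proves (A5) and bounds the contribution of the earlier stages to (A3). A stage $j'>j$ contributes at most $C2^{-j'}/D_{j'}\le C2^{-j'}\de^2D_j^{1-n}$ to (A3). Since $\underline c_j\ge1$, (A3) follows.

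For (A4), let $e'$ be of stage $j'$ and not in a cluster with $e$. Since $c_e\ge1$, its term is at most $C2^{-j'}D_{j'}^{-1/2}\le C2^{-j'}\de$. There remain at most $11$ terms. If $e$ is in ring $i\geq 1$ and $e'$ is in ring $i-1$, the term is at most $C(c_{i-1}/\rho_{i-1})^{(n-1)/2}\le C\de$, by the definition of $c_i$. In the other cases $c_{e'}\le Cc_e$, and the term is at most $C(c_e/d_{ee'})^{n-3/2}\le C\de$.
\end{proof}

\section{The gluing construction.}\label{s5}
Let $\ve=\de^{1/(2n)}$. A point of the space $\cK$ consists of values for all the parameters of all the stages, together with a $G$-equivariant family of functions $\psi_e\in\cX$, one for each neck, with $\|\psi_e\|_\cX\le\ve$. We give $\cK$ the topology of convergence of each parameter and locally uniform convergence of each $\psi_e$. This convergence implies that $\psi_e$ converges locally in $C^2$ and that the constants $\psi^\pm_{e,\infty}$ converge. The set $\cK$ is compact and convex in a Fr\'echet space.

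\medskip\noindent{\sc The sheets and the necks.}
Fix a point of $\cK$. For $r_e\ge2c_e$ define
\[
F_e^\pm(x)=c_e\,\big(\kappa+\psi^\pm_{e,\infty}-\psi_e^\pm\big)\Big(\frac{x-p_e}{c_e}\Big).
\]
Then $F_e^\pm=(1+O(\ve))\,c_e\kappa(r_e/c_e)$. Wherever $c_e\le C\de r_e$, we have
\begin{equation}\label{far}
F_e^\pm=(1+O(\ve))\,q_e\Gamma(r_e),\qquad\nabla F_e^\pm=\nabla\big(q_e\Gamma(r_e)\big)+O(\ve\,q_er_e^{1-n}).
\end{equation}
Sheet $k$ is the graph over $\Omega_k=\{x:r_e\ge3c_e\text{ for all }e\in N_k\}$ of
\[
u_k=h_k+\sum_{e\in E_k}F_e^--\sum_{e\in E_{k-1}}F_e^+ ,
\]
where the $h_k$ with $k\ge1$ will be defined shortly. By (A2), the series converges in $C^2$ on bounded sets, uniformly on $\cK$.

For $e\in E_k$, the functions $P_e^+=u_{k+1}+F_e^+$ and $P_e^-=u_k-F_e^-$ are defined on all of $B(p_e,6c_e)$. On $\cC^\pm\cap\{r\le5\}$ put
\[
\beta_e=\pm\chi(r)\,\frac{P_e^\pm(p_e+c_ey)-P_e^\pm(p_e)}{c_e}.
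\]
By (A4), $\|\beta_e\|_{C^{2,1/2}}\le C\de$. Over $3\le r\le5$, the two ends of $(p_e,0)+c_e\cC_{\psi_e+\beta_e}$ are vertical translates of the graphs of $u_{k+1}$ and $u_k$. One vertical translation matches both ends exactly when the {\it mismatch}
\[
m_e=P_e^+(p_e)-P_e^-(p_e)-c_e\big(2T+\psi^+_{e,\infty}+\psi^-_{e,\infty}\big)
\]
vanishes. The heights enter $m_e$ only through the summand $h_{k+1}-h_k$. For $k\ge0$, we define $h_{k+1}-h_k$ by requiring that $m_e=0$ on the principal orbit of level $k$.

\begin{lemma}\label{mis}
If $e\in E_k$ is principal, then $h_{k+1}-h_k=(2T+O(\ve))c_e$. If $e$ is in ring $i\ge1$ of some stage, then
\begin{equation}\label{mismatch}
m_e=q_{i-1}\rho_{i-1}^{2-n}\,\big(V(a_i,b_i)-2T\sigma_i+O(\ve)\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $e\in E_k$ be of stage $j$. We have
\[
P_e^+-P_e^-=h_{k+1}-h_k+\sum_{E_{k+1}}F^-_{e'}+\sum_{E_{k-1}}F^+_{e'}-\sum_{E_k-\{e\}}(F^+_{e'}+F^-_{e'}).
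\]
At $p_e$, the necks that are not in a cluster with $e$ contribute $O(1)=O(\de c_e)$, by (A1) and (A2). If $e$ is principal, the remaining necks also contribute $O(\de c_e)$. This proves the first statement.

Now let $e$ be in ring $i\ge1$. Either $k<0$, or the principal orbit of level $k$ belongs to an earlier stage. So $0\le h_{k+1}-h_k\le\de c_e$ by~(\ref{choice}). By~(\ref{far}), the four necks of ring $i-1$ in the cluster of $e$ contribute $(1+O(\ve))q_{i-1}\rho_{i-1}^{2-n}V(a_i,b_i)$. Rings $i$ and $i+1$ contribute $O(\de c_i)$. The definition of $c_i$ now gives~(\ref{mismatch}).
\end{proof}

\noindent{\sc The equations.}
The mean curvature of a sheet is not the sum of those of its summands. We distribute the difference among the necks, so that an error produced by large necks alone is never assigned to a much smaller one.

Fix a sheet $k$ and write $u_k=h_k+\sum_{e\in N_k}f_e$, where $f_e$ is $F_e^-$ or $-F_e^+$. With the orbits $O_m$ of (A5), let $O_{\ge m}=\bigcup_{l\ge m}O_l$ and
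\[
w_m=\sum_{e\in O_{\ge m}}f_e,\qquad I_m=\cM(w_m)-\cM(w_{m+1})-\sum_{e\in O_m}\cM(f_e).
\]
Let $\varrho_m=\min_{e\in O_{\ge m}}r_e$. For $e\in O_{\ge m}$, let $\theta_{m,e}(x)$ be the fraction of the volume of $B(x,\varrho_m(x)/2)$ on which $r_e=\varrho_m$. These functions are nonnegative and have sum $1$. They are locally Lipschitz, with $|\nabla\theta_{m,e}|\le C/\varrho_m$, and $\theta_{m,e}$ vanishes unless $r_e\le2\varrho_m$. Define
\[
R_{e,k}=\sum_{m\,:\,e\in O_{\ge m}}\theta_{m,e}\,I_m .
\]
This finite sum makes sense wherever $r_e\ge2c_e$. Indeed, by (A1), $\theta_{m,e}$ vanishes on $\{r_{e'}\le3c_{e'}\}$ for every other $e'\in O_{\ge m}$. Since $w_m\to0$ locally in $C^2$, summation over $m$ gives
\begin{equation}\label{split}
\cM(u_k)=\sum_{e\in N_k}\big(\cM(f_e)+R_{e,k}\big)\quad\text{on }\Omega_k .
\end{equation}
The series involved converge absolutely, by (A2) and by~(\ref{cubic}) below.

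Let $\zeta(r)=\chi(r-1)$. For $e\in E_k$ put $R_e^+=R_{e,k+1}$ and $R_e^-=R_{e,k}$, and define
\[
S_e=(1-\zeta)\big(\cH(\psi_e)-\cH(\psi_e+\beta_e)\big)\mp\zeta\,c_e\,R_e^\pm(p_e+c_ey)\quad\text{on }\cC^\pm .
\]
We will solve the system
\begin{equation}\label{system}
\cH(\psi_e)=S_e+\lambda_e\cdot Z,\qquad\lambda_e\in\R^n,\quad\text{for all necks }e.
\end{equation}

\begin{lemma}\label{source}
At every point of $\cK$, $\ \|S_e\|_\cY\le C\de^{1/(2n-2)}$.
\end{lemma}
\begin{proof}
The first term of $S_e$ is supported in $\{r\le4\}$ and has norm $O(\de)$. To estimate the second, normalize so that $p_e=0$ and $c_e=1$. This is allowed because (A4) and (A5) are scale invariant. Fix $x$ with $r=|x|\ge3$, and let $B=B(x,r/10)$. Let $\|\cdot\|$ be the $C^{0,1/2}$ norm on $B$, and let $\langle v\rangle$ be the $C^{1,1/2}$ norm of $\nabla v$ on $B$, both made scale invariant by powers of $r$.

We have $\cM(v)=\mathrm{div}\,\Psi(\nabla v)$, where $\Psi$ is smooth and odd, so that $D^2\Psi(0)=0$. Also,
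\[
\Psi(p+p')-\Psi(p)-\Psi(p')=\int_0^1\!\!\int_0^1D^2\Psi(sp+s'p')(p,p')\,ds\,ds' .
\]
Hence, when $\langle v\rangle,\langle w\rangle\le C$,
\begin{equation}\label{cubic}
\|\cM(v+w)-\cM(v)-\cM(w)\|\le\frac Cr\,\langle v\rangle\langle w\rangle\big(\langle v\rangle+\langle w\rangle\big).
\end{equation}

Consider an index $m$ such that $\theta_{m,e}$ does not vanish identically on $B$. Then $\|\theta_{m,e}\|\le C$. Every $e'\in O_{\ge m}-\{e\}$ satisfies $r_{e'}\ge r/4$ on $B$, and hence $r_{e'}\ge d_{ee'}/6$. Therefore
\begin{equation}\label{two}
\langle f_{e'}\rangle\le Cq_{e'}\,r^{1-n}\qquad\text{and}\qquad\langle f_{e'}\rangle\le Cq_{e'}\,d_{ee'}^{3/2-n}\,r^{-1/2}.
\end{equation}
By (A4), the sum of these quantities is at most $C\de r^{-1/2}$. Moreover $\langle f_e\rangle\le Cr^{1-n}$.

Add the functions $f_{e'}$, $e'\in O_m$, to $w_{m+1}$ one at a time. This writes $I_m$ as a sum of terms $\cM(v+f_{e'})-\cM(v)-\cM(f_{e'})$, in which $v$ does not contain $f_{e'}$. By~(\ref{cubic}), a term with $e'=e$ has norm at most $C\de r^{-n-1}$, and a term with $e'\ne e$ has norm at most $Cr^{-2}\langle f_{e'}\rangle$.

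Now sum over all the indices $m$ under consideration. The necks $e'\ne e$ that occur lie in the orbit of $e$ or in earlier orbits, and each occurs once. By~(\ref{two}), (A4) and (A5), they satisfy $\sum\langle f_{e'}\rangle\le C\min(\de,r^{1-n})$. Consequently
\[
\|R_e^\pm\|\le Cr^{-2}\min(\de,r^{1-n})\le C\de^{1/(2n-2)}\,r^{-n-1/2}.\qedhere
\]
\end{proof}

\noindent{\sc The fluxes.}
For a ball $B\subset\R^n$ with outward unit normal $\nn$, put
\[
\mathrm{Fl}(u,B)=\frac1{|\mathbb S^{n-1}|}\int_{\partial B}\Big(\frac{\partial_\nn u\,\nabla u}{\sqrt{1+|\nabla u|^2}}-\sqrt{1+|\nabla u|^2}\;\nn\Big).
\]
Up to the factor $-|\mathbb S^{n-1}|$, this is the horizontal part of the integral of the outward conormal of the graph. The integrand is the normal component of a tensor whose divergence is $\cM(u)\nabla u$. The {\it force} on $e\in E_k$ is
\[
\Phi_e=\mathrm{Fl}\big(u_k,B(p_e,4c_e)\big)+\mathrm{Fl}\big(u_{k+1},B(p_e,4c_e)\big).
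\]

\begin{lemma}\label{solves}
Suppose that~{\rm(\ref{system})} holds. Then $\cM(u_k)=0$ on $\Omega_k$ for all $k$, and $\cH(\psi_e+\beta_e)=\lambda_e\cdot Z$ on $\{r\le5\}$ for all $e$. If $\Phi_e=0$, then $\lambda_e=0$.
\end{lemma}
\begin{proof}
On $\cC^\pm\cap\{r\ge2\}$ we have $\cH(\psi_e)=\pm c_e\cM(f_e)$, where $f_e$ refers to the corresponding sheet $k$. For $3\le r\le5$ we have $\cH(\psi_e+\beta_e)=\pm c_e\cM(u_k)$. So~(\ref{system}) gives $\cM(f_e)+R_{e,k}=0$ on $\{r_e\ge4c_e\}$. By~(\ref{split}), $\cM(u_k)=0$ outside the balls $\{r_e\le4c_e\}$.

On $\{3c_e\le r_e\le4c_e\}$, (\ref{split}) reduces to $\cM(u_k)=\cM(f_e)+R_{e,k}$, while~(\ref{system}) reads
\[
(1-\zeta)\cM(u_k)+\zeta\big(\cM(f_e)+R_{e,k}\big)=0 .
\]
Thus $\cM(u_k)=0$ there as well. On $\{r\le3\}$, (\ref{system}) is the equation $\cH(\psi_e+\beta_e)=\lambda_e\cdot Z$.

By the divergence theorem, $\Phi_e$ is a nonzero multiple of $\int(\lambda_e\cdot Z)\,\nu_e'$. Here the integral is over $\cC_{\psi_e+\beta_e}$, and $\nu'_e$ is the horizontal part of its normal. The matrix $\int\nu'_e\otimes Z$ differs by $O(\ve)$ from a fixed positive multiple of the identity, so it is invertible.
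\end{proof}

By symmetry, the force on a central neck vanishes, and the force on an apex is parallel to $\ee_1$. In a given stage, the force on the neck of ring $i$ centered at $s_i\ee_1+\rho_i\vv_i$ has the form $\Phi_i^{\rm ax}\ee_1+\Phi_i^{\rm rad}\vv_i$. Let $\Phi^{\rm tot}$ be the $\ee_1$-component of the sum of the forces on the cluster in $\{x_1>0\}$.

\begin{lemma}\label{forces}
Suppose that~{\rm(\ref{system})} holds. Then in each stage $j$, and for $i\ge1$,
\begin{align}
(\Phi_i^{\rm ax},\Phi_i^{\rm rad})&=q_iq_{i-1}\rho_{i-1}^{1-n}\,\big[\nabla V(a_i,b_i)+O(\ve)\big],\label{f1}\\
(\Phi_0^{\rm ax},\Phi_0^{\rm rad})&=q_0^2L_j^{1-n}\,\Big[(0,\mu_*)-\frac{\mu\,(a_0,1)}{(1+a_0^2)^{n/2}}+O(\ve)\Big],\label{f2}\\
\Phi^{\rm tot}&=q_0^2D_j^{1-n}\,\big[2^{2-n}(\mu^2-4\mu+16)-\mu\mu'+O(\ve)\big].\label{f3}
\end{align}
\end{lemma}
\begin{proof}
Let $E'$ be a finite set of necks, $K$ the set of sheets on which they lie, and $B$ a ball of radius $\varrho$. Assume that, among the necks on the sheets in $K$, exactly those of $E'$ have centers in $B$, and that all of them satisfy $c_e\le C\de r_e$ on $\partial B$. Since the sheets are minimal,
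\[
\sum_{e\in E'}\Phi_e=\sum_{k\in K}\mathrm{Fl}(u_k,B).
\]

For $k\in K$ let $\tau_k=\max_{\partial B}\sum_{N_k}q_er_e^{1-n}$. Applying (A4) to the nearest neck shows that $\tau_k\le C\de$. Put
\[
U_k=\sum_{E_k}q_e\Gamma(r_e)-\sum_{E_{k-1}}q_e\Gamma(r_e).
\]
By~(\ref{far}), the integrand of $\mathrm{Fl}(u_k,B)$ equals
\[
-\nn+\big(\partial_\nn U_k\,\nabla U_k-\tfrac12|\nabla U_k|^2\,\nn\big)+O(\ve\tau_k^2).
\]
The first term has integral zero. The second comes from a tensor that is divergence free away from the poles. Near a pole, write $U_k=\pm q_e\Gamma(r_e)+U$ with $U$ smooth. The integral of the second term over a small sphere about $p_e$ then tends to $\mp|\mathbb S^{n-1}|\,q_e\nabla U(p_e)$. Adding the contributions of the two sheets of each neck gives
\begin{equation}\label{coulomb}
\sum_{e\in E'}\Phi_e=\sum_{e\in E'}\sum_{e'\sim e}\alpha_{ee'}\,q_eq_{e'}\frac{p_e-p_{e'}}{d_{ee'}^n}+O\Big(\ve\varrho^{n-1}\sum_{k\in K}\tau_k^2\Big),
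\end{equation}
where $\alpha_{ee'}=2$ for equal levels and $\alpha_{ee'}=-1$ for consecutive levels. We apply this formula in three cases.

\begin{enumerate}[(C1)]
\item Let $E'=\{e\}$ with $e$ in ring $i\ge1$. Take $B=B(p_e,\varrho)$ with $\varrho=\rho_{i-1}c_i/c_{i-1}$. By~(\ref{ratio}), $c_i\le\de\varrho$ and $\varrho\le C\de\rho_{i-1}$, so the assumptions hold by (A1). This radius satisfies $q_i\varrho^{1-n}=q_{i-1}\rho_{i-1}^{1-n}$. By (A1) and (A3), $\tau_k\le Cq_{i-1}\rho_{i-1}^{1-n}$ on both sheets. So the error in~(\ref{coulomb}) is $O(\ve\,q_iq_{i-1}\rho_{i-1}^{1-n})$.

The four nearby necks of ring $i-1$ give the main term of~(\ref{f1}). By~(\ref{ratio}), (A1) and (A3), all other necks give $O(\de)$ inside the bracket.

\item Let $E'=\{e\}$ with $e$ in ring $0$, and take $B=B(p_e,L_j/4)$. Now $\tau_k\le Cq_0L_j^{1-n}$. The other three necks of the same square give the radial term $2(2^{1-n}+2\cdot2^{-n/2})=\mu_*$ in~(\ref{f2}). The nearby apex gives the second term, and all other necks give $O(\de)$.

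\item Let $E'$ be the cluster in $\{x_1>0\}$, and take $B=B(D_j\ee_1,D_j/2)$. The assumptions hold by (A2) and (A3). By (A3), $\tau_k$ is at most $CD_j^{1-n}$ times the largest $q_e$ of stage $j$ on sheet $k$. So~(\ref{ratio}) gives $\sum\tau_k^2\le Cq_0^2D_j^{2-2n}$.

The terms of~(\ref{coulomb}) with $e,e'\in E'$ cancel in pairs. We compute the rest in units of $q_0^2D_j^{1-n}$. The apex and ring $0$ interact with those of the opposite cluster to give $2^{1-n}(2\mu^2-8\mu+32)+O(\de)$. The central neck gives $-\mu\mu'$. The remaining terms have sum $O(\de)$, by~(\ref{ratio}) and (A3). This proves~(\ref{f3}).\qedhere
\end{enumerate}
\end{proof}

\begin{proposition}\label{fixed}
For $\de$ small, there is a point of $\cK$ at which~{\rm(\ref{system})} holds and $m_e=0$, $\lambda_e=0$ for all $e$.
\end{proposition}
\begin{proof}
To each parameter $\pi$ of each stage we attach a function $\Lambda_\pi$ on $\cK$:
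\[
\begin{array}{c|ccccc}
\pi&a_i\ (i\ge0)&b_i\ (i\ge1)&\sigma_i\ (i\ge1)&\mu&\mu'\\ \hline
\rule{0pt}{13pt}\Lambda_\pi&\Phi_i^{\rm ax}&\Phi_i^{\rm rad}&m_e\text{ on ring }i&\Phi_0^{\rm rad}&\Phi^{\rm tot}
\end{array}
\]
Define a map on $\cK$ as follows. Replace each $\pi$ by the point of its interval closest to $\pi+\Lambda_\pi$, and replace each $\psi_e$ by
\[
\cR\big(S_e-(\cH(\psi_e)-\cL\psi_e)\big).
\]
The new family is $G$-equivariant. By~(\ref{quad}) and Lemma~\ref{source}, its members have norm at most $C(\de^{1/(2n-2)}+\ve^2)\le\ve$. So the map sends $\cK$ to itself.

The map is continuous. Indeed, the series defining $u_k$ and $w_m$ converge uniformly on $\cK$, and the $\theta_{m,e}$ depend continuously on the centers. So each $\Lambda_\pi$ is continuous, and $S_e$ is continuous for locally uniform convergence. The last sentence of Proposition~\ref{linear} then applies.

By the Schauder-Tychonoff theorem there is a fixed point. There~(\ref{system}) holds, so Lemma~\ref{forces} applies. Consider the brackets in~(\ref{mismatch}) and~(\ref{f1})--(\ref{f3}) without their error terms. By the choice of $a_*,b_*,\mu_\pm$ and by~(\ref{boxes}), the expression attached to $\pi$ is positive when $\pi$ is at its lower end point, and negative when $\pi$ is at its upper end point. This holds whatever the other parameters are, with a margin depending only on $n$. For $\de$ small, $\Lambda_\pi$ has the same signs. Hence no parameter of the fixed point is at an end point, and so all the $\Lambda_\pi$ vanish.

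Thus all the mismatches and all the forces on rings vanish. Since $\Phi^{\rm tot}=0$, the forces on the apexes vanish too. Lemma~\ref{solves} gives $\lambda_e=0$ for all $e$.
\end{proof}

\section{The proof of Theorem~\ref{main}.}\label{s6}
Take the point of $\cK$ given by Proposition~\ref{fixed}. For each $e$, let $\mathcal N_e$ be the part $\{r\le3\}$ of $(p_e,0)+c_e\cC_{\psi_e+\beta_e}$, translated vertically to match its two sheets. The sheets and the $\mathcal N_e$ form an immersed hypersurface $M$ without boundary. It is minimal by Lemma~\ref{solves}, and hence smooth.

Extend each $F_e^\pm$ from $\{r_e\ge3c_e\}$ to a continuous function $\widehat F_e^\pm$ on $\R^n$ that is harmonic in $B(p_e,3c_e)$. Its gradient in that ball is $O(\ve)$, and
\[
\widehat F_e^\pm=(1+O(\ve))\,K_e\ \text{ on }\R^n,\qquad K_e=c_e\,\kappa\big(\max(3,r_e/c_e)\big).
\]
Let $\widehat u_k\colon\R^n\to\R$ be the resulting extension of $u_k|_{\Omega_k}$. By (A4), $|\nabla\widehat u_k|\le C$.

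\begin{lemma}\label{emb}
We have $\widehat u_k<\widehat u_{k+1}$ for all $k$. The hypersurface $M$ is embedded, connected and complete.
\end{lemma}
\begin{proof}
Discarding the positive terms that come from $E_{k-1}$, we get
\begin{equation}\label{gap}
\widehat u_{k+1}-\widehat u_k\ge h_{k+1}-h_k+(1-C\ve)\sum_{E_{k+1}}K_e-(2+C\ve)\sum_{E_k}K_e .
\end{equation}
If $k\geq 0$, the sum of $K_e$ over the principal orbit of $E_k$ is at most $(\kappa(3)+C\de)c_e$. Since $\kappa(3)<T$, Lemma~\ref{mis} shows that $h_{k+1}-h_k$ outweighs these terms of~(\ref{gap}). If $k<0$, there is no principal orbit, and $h_{k+1}-h_k\ge0$.

The other necks of $E_k$ form squares, each of which is the part of a ring $i\ge1$ in one cluster. Let $Q$ be the sum of $K_e$ over such a square. Let $Q'$ be the sum over the square of ring $i-1$ in the same cluster, which lies in $E_{k+1}$. We claim that
\begin{equation}\label{dom}
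(2+C\ve)\,Q<(1-C\ve)\,Q'\quad\text{on }\R^n .
\end{equation}
Given $x$, let $p_e$ be the nearest center of the first square, and put $r=r_e(x)$.

Suppose that $r\le\sqrt\de\,\rho_i$. By~(\ref{mismatch}) and $m_e=0$, we have $Q'(p_e)=(2T+O(\ve))c_i$. Also $Q'(x)=(1+O(\sqrt\de))Q'(p_e)$, while $Q(x)\le(\kappa(3)+C\de)c_i$. This gives~(\ref{dom}) at $x$.

Suppose instead that $r\ge\sqrt\de\,\rho_i$. Then $Q(x)\le Cq_ir^{2-n}$, and
\[
Q'(x)\ge C^{-1}q_{i-1}(r+\rho_i)^{2-n}\ge C^{-1}\de^{(n-2)/2}\,q_{i-1}\,r^{2-n}.
\]
Since $q_i\le C\de^{n-1}q_{i-1}$, we get $Q(x)\le C\de\,Q'(x)$. This proves~(\ref{dom}).

Different squares of $E_k$ are paired with different squares of $E_{k+1}$, and every level contains such a square. So the right side of~(\ref{gap}) is positive.

Let $e\in E_k$. After translating and dividing by $c_e$, $\mathcal N_e$ is $O(\ve)$-close in $C^2$ to $\cC\cap\{r\le3\}$. In the same coordinates, the graphs of $\widehat u_{k+1}$ and $\widehat u_k$ over $\{r\le3\}$ are $O(\ve)$-close in $C^1$ to the horizontal balls at heights $\pm(T-\kappa(3))$, and their boundaries form $\partial\mathcal N_e$. So $\mathcal N_e$ is embedded, and its interior lies strictly between these two graphs. Necks of the same level project into disjoint balls. It follows that $M$ is embedded.

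Each $\Omega_k$ is connected and each $E_k$ is nonempty, so $M$ is connected. Finitely many sheets together with their necks form a properly embedded piece of $M$. Hence a divergent path in $M$ either is unbounded in $\R^{n+1}$ or crosses necks of infinitely many levels. All sizes are at least $1$, so the path has infinite length in both cases.
\end{proof}

\begin{lemma}
The estimates~{\rm(\ref{curv})} are satisfied by $M$.
\end{lemma}
\begin{proof}
We have $|A|\le C/c_e$ on $\mathcal N_e$, and $|A|\le C\sum_{e\in N_k}q_er_e^{-n}$ on sheet $k$.

Let $e\in N_k$ be of stage $j$, so that $-j\le k\le3j$. By Lemma~\ref{mis}, (A2) and~(\ref{choice}), $|\widehat u_k(0)|\le CD_j$. Thus $|X|\le C(D_j+r_e)$ on sheet $k$ and on $\mathcal N_e$. Since $\omega$ is a decay rate, the last inequality in~(\ref{choice}) gives
\[
\omega(|X|)\ge\frac{D_j\,\omega(D_j)}{C(D_j+r_e)}\ge\frac{2^j}{C\de\,c_e(1+r_e/D_j)}\ge\frac{2^j}{C\de\,(c_e+r_e)} .
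\]
So $|A|\le C\de\,\omega(|X|)$ on $\mathcal N_e$. On sheet $k$ we get $q_er_e^{-n}\le1/r_e\le C\de\,2^{-j}\omega(|X|)$. Summing over $N_k$ gives $|A|\le C\de\,\omega(|X|)$ there too. For $\de$ small, this is the first estimate.

For $p>n$, Minkowski's inequality gives $\|A\|_{L^p(M)}\le C\sum_ec_e^{n/p-1}$. The sum is finite, because stage $j$ has at most $32j$ necks and their sizes are at least $2^j$.
\end{proof}

\begin{proposition}
Suitable choices of the sequence $(h_k)_{k\le0}$ give hypersurfaces of types~1 and~2 in Theorem~\ref{main}.
\end{proposition}
\begin{proof}
For $k\le-1$, the necks on sheet $k$ belong to rings of stages $j\ge|k|$. By (A2),
\begin{equation}\label{lowsheets}
B(0,D_{|k|}/4)\subset\Omega_k,\qquad|u_k-h_k|\le C2^{-|k|}\ \text{ on this ball}.
\end{equation}
Likewise, $\widehat u_{3j-2}\ge h_{3j-2}-C$ on $B(0,D_j/4)$, and $h_{3j-2}\to\infty$ by Lemma~\ref{mis}.

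Put $h_{-\infty}=\lim_{k\to-\infty}h_k\in[-\infty,0]$. The increasing sequence $\widehat u_k$ therefore tends locally uniformly to $h_{-\infty}$ as $k\to-\infty$, and to $+\infty$ as $k\to+\infty$. So $M$ lies in $\{t>h_{-\infty}\}$, and every compact subset of this region meets only finitely many sheets and necks. That is, $M$ is properly embedded in $\{t>h_{-\infty}\}$.

For type~1, take $h_k=0$ for all $k\le0$. By~(\ref{lowsheets}), the sheets accumulate at every point of $\{t=0\}$. Hence $M$ is not proper, and $\overline M=M\cup\{t=0\}$.

For type~2, let $h_k\to-\infty$ so slowly that, for every positive integer $m$, at least $\Theta(2m)/|B(0,1)|$ indices $k\le-1$ have $h_k\ge-m$. Then $M$ is proper in $\R^{n+1}$. By~(\ref{lowsheets}), each of these indices gives a graph over $B(0,1)$ inside $M\cap\B(m+C)$, and these graphs are disjoint. For $R$ large there is an integer $m$ with $m+C\le R\le2m$, and so $\mathrm{Vol}(M\cap\B(R))\ge\Theta(2m)\ge\Theta(R)$. Theorem~\ref{main} is now proved.
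\end{proof}

\begin{thebibliography}{99}
\bibitem{an} M. T. Anderson. The compactification of a minimal submanifold in Euclidean space by the Gauss map. IHES preprint, 1984.
\bibitem{am} S. Aryan and A. D. McWeeney. On the Calabi-Yau conjectures for minimal hypersurfaces in higher dimensions. arXiv:2602.16048.
\bibitem{amt} S. Aryan, A. D. McWeeney and G. Tinaglia. Calabi-Yau conjecture for minimal hypersurfaces in $\R^4$ with bounded geometry. arXiv:2608.04364.
\bibitem{bjm} G. P. Bessa, L. Jorge and J. F. Montenegro. Complete submanifolds of $\R^n$ with finite topology. {\it Comm. Anal. Geom.} 15, 2007.
\bibitem{cy} S. Y. Cheng and S. T. Yau. Differential equations on Riemannian manifolds and their geometric applications. {\it Comm. Pure Appl. Math.} 28, 1975.
\bibitem{cl} O. Chodosh and C. Li. Stable minimal hypersurfaces in $\R^4$. {\it Acta Math.} 233, 2024.
\bibitem{clms} O. Chodosh, C. Li, P. Minter and D. Stryker. Stable minimal hypersurfaces in $\R^5$. arXiv:2401.01492.
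\bibitem{cm1} T. H. Colding and W. P. Minicozzi II. The space of embedded minimal surfaces of fixed genus in a 3-manifold IV; Locally simply connected. {\it Ann. of Math.} 160, 2004.
\bibitem{cm2} T. H. Colding and W. P. Minicozzi II. The Calabi-Yau conjectures for embedded surfaces. {\it Ann. of Math.} 167, 2008.
\bibitem{co} A. Coutant. Ph.D. thesis, Universit\'e Paris-Est, 2012.
\bibitem{dkw} M. del Pino, M. Kowalczyk and J. Wei. On De Giorgi's conjecture in dimension $N\ge9$. {\it Ann. of Math.} 174, 2011.
\bibitem{fp} S. Fakhi and F. Pacard. Existence result for minimal hypersurfaces with a non-zero finite number of planar ends. {\it Manuscripta Math.} 103, 2000.
\bibitem{ka} N. Kapouleas. Complete constant mean curvature surfaces in Euclidean three-space. {\it Ann. of Math.} 131, 1990.
\bibitem{ma} L. Mazet. Stable minimal hypersurfaces in $\R^6$. arXiv:2405.14676.
\bibitem{mpr2} W. H. Meeks III, J. P\'erez and A. Ros. Limit leaves of an $H$ lamination are stable. {\it J. Differential Geom.} 84, 2010.
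\bibitem{mpr} W. H. Meeks III, J. P\'erez and A. Ros. Structure theorems for singular minimal laminations. arXiv:1602.03197.
\bibitem{mr1} W. H. Meeks III and H. Rosenberg. The uniqueness of the helicoid. {\it Ann. of Math.} 161, 2005.
\bibitem{mr2} W. H. Meeks III and H. Rosenberg. The minimal lamination closure theorem. {\it Duke Math. J.} 133, 2006.
\bibitem{mr3} W. H. Meeks III and H. Rosenberg. Maximum principles at infinity. {\it J. Differential Geom.} 79, 2008.
\bibitem{mo} J. Moser. On Harnack's theorem for elliptic differential equations. {\it Comm. Pure Appl. Math.} 14, 1961.
\bibitem{qy} H. Qiu and J. Yin. A residual counterexample to the finite genus finite index conjecture on $\mathbb{RP}^3$. arXiv:2612.16193.
\bibitem{ro} H. Rosenberg. Intersection of minimal surfaces of bounded curvature. {\it Bull. Sci. Math.} 125, 2001.
\bibitem{tr} M. Traizet. An embedded minimal surface with no symmetries. {\it J. Differential Geom.} 60, 2002.
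\end{thebibliography}
\end{document}
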